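# Optimal rates of convergence for global estimation of dose–response curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the minimax rate for estimating the dose–response curve of a continuous treatment under integrated squared error. The outcome regression and the joint density of treatment and covariates are unknown and Hölder smooth, with separate indices in the treatment and covariate directions, and the density is at least as smooth as the regression. The rate is sharp up to constants and has three regimes. It is polynomially faster than the best available rate whenever the latter is slower than the univariate regression rate.

The lower bound uses the two-directional argument of Cai and Zhou, with a hypercube along the treatment axis and a mixture along the covariate axes. The upper bound is attained by a multiresolution estimator followed by projection onto estimated eigenspaces. On an open set of smoothness indices, the whole curve can be estimated at a polynomially faster rate than its value at any fixed interior point.

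## 1. Introduction

The dose–response curve is the basic measure of the effect of a continuous treatment. Let $(X_i,A_i,Y_i)$, $1\le i\le n$, be independent copies of $(X,A,Y)\in[0,1]^d\times[0,1]\times[0,1]$, consisting of covariates, a treatment and an outcome. Write $f(a,x)$ for the density of $(A,X)$, $p(x)=\int f(a,x)\,da$ for the density of $X$, and $\mu(a,x)=\mathbb E(Y\mid A=a,X=x)$. The curve is
$$\theta(a)=\int\mu(a,x)p(x)\,dx .$$
In the absence of unmeasured confounding, $\theta(a)$ is the mean outcome when every unit receives dose $a$.

Many estimators are available, including the partial means of Newey (1994), the doubly robust smoothers of Kennedy et al. (2017) and the two-stage kernel ridge regression of Kim and Wang (2026). Under enough smoothness, the rate of univariate regression can be attained. For rough nuisance functions, the fastest known rates are those of the higher-order estimator of Bonvini and Kennedy (2026). They conjectured that their rate is optimal under suitable conditions and left the minimax rate in Hölder models open; see also Cinelli et al. (2025).

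In this paper we find that rate for the curve as a whole. Think of $\mu$ as a matrix whose rows are doses and whose columns are covariate values. Then $\theta$ is a vector of weighted row sums. Each sum is hard to estimate because of uncertainty along its row, and the loss accumulates over the rows. Cai and Zhou (2012) met the same structure in sparse covariance estimation and treated it by combining the methods of Le Cam and Assouad. Here the rows also share a nuisance function, and this sharing changes the rate.

Let $\mathcal H(\alpha,s;B)$ be the set of functions $g$ on $[0,1]^{1+d}$ such that every section $g(\cdot,x)$ has $C^\alpha$ norm at most $B$ and every section $g(a,\cdot)$ has $C^s$ norm at most $B$. The $C^\tau$ norm is the maximum of the sup norms of the derivatives of order less than $\tau$ and the Hölder seminorm of the highest of them. For fixed $B\ge2$, let $\mathcal P$ be the set of distributions with
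$$\mu\in\mathcal H(\alpha,s;B),\qquad f\in\mathcal H(\beta,t;B),\qquad f\ge 1/B .$$
Throughout the paper we assume
$$\beta\ge\alpha>0,\qquad t\ge s>0. \tag{1}$$
Define
$$N_0=2+\frac1\alpha,\qquad N_1=1+\frac{d+t/\beta+\min(s/\alpha,\,t/\beta)}{2(s+t)},\qquad N_2=\frac{d+4s+s/\alpha+t/\beta}{2(s+t)},$$
and $N=\max(N_0,N_1,N_2)$. The letters $c,C$ denote positive constants depending only on $(\alpha,\beta,s,t,d,B)$, and $\asymp$ denotes equality up to such constants. Sections 3 and 4 together give the following result.

**Theorem 1.** *Under (1),*
$$\inf_{\hat\theta}\sup_{P\in\mathcal P}\ \mathbb E\int_0^1\{\hat\theta(a)-\theta(a)\}^2da\ \asymp\ n^{-2/N}.$$

The exponent $N_0$ gives the univariate regression rate. Each of the three exponents can be the largest. In particular, $N_2>N_1$ exactly when $2(t-s)<s/\alpha-t/\beta$.

For comparison, when its higher-order remainder is negligible, the estimator of Bonvini and Kennedy has mean squared error of order $n^{-2/N_0}+n^{-2/N'}$ at each dose, where
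$$N'=1+\frac1\alpha+\frac d{2(s+t)} .$$
Since $\max(N_1,N_2)\le N'-1/(2\alpha)$, Theorem 1 gives a polynomial improvement whenever $d>2(s+t)$. If all four indices equal $s$, the minimax rate is
$$n^{-2s/(2s+1)}+n^{-8s/(4s+d+2)},$$
so the elbow is at $s=(d-2)/4$ rather than $d/4$.

The closest minimax results concern binary treatments. Robins et al. (2009) used mixtures over random signs, in the manner of Birgé and Massart (1995), to bound the risk for a mean response. Kennedy et al. (2024) localized these mixtures to treat the conditional average treatment effect at a point. Liu and Neykov (2026) obtained global rates for that effect with a construction involving many fuzzy hypotheses. Our perturbations within a single cell descend from these papers. The new feature is that many rows use the same random signs. As a result, integrated and pointwise estimation can have different exponents.

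The paper is organized as follows. Section 2 presents the lower bound tools, and Section 3 applies them. Section 4 constructs a rate-optimal estimator. Section 5 compares integrated and pointwise risks, and Section 6 discusses the scope of the results. The remaining proofs are in Section 7.

## 2. General lower bound tools

Write $\|\mathbb P\wedge\mathbb Q\|=\int\min(d\mathbb P,d\mathbb Q)$. The first tool is Lemma 3 of Cai and Zhou (2012) for squared $L^2$ loss, combined with their Lemma 4. Their second parameter is a matrix of rows, but by relabeling it may range over any finite set.

**Lemma 1 (Le Cam–Assouad).** *Let $P_{\gamma,\lambda}\in\mathcal P$ be indexed by $\gamma\in\{\pm1\}^r$ and by $\lambda$ in a finite set. Let $\bar{\mathbb P}_\gamma$ be the average of $P_{\gamma,\lambda}^{\otimes n}$ over $\lambda$. Suppose that*
$$\|\theta_{\gamma,\lambda}-\theta_{\gamma',\lambda'}\|_2^2\ge\Delta\cdot\#\{i:\gamma_i\ne\gamma_i'\}$$
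*for all pairs of indices. Then every estimator satisfies*
$$\max_{\gamma,\lambda}\mathbb E\|\hat\theta-\theta_{\gamma,\lambda}\|_2^2\ge\frac{\Delta r}{8}\min\|\bar{\mathbb P}_\gamma\wedge\bar{\mathbb P}_{\gamma'}\|,$$
*where the minimum is over $\gamma,\gamma'$ that differ in one coordinate.*

The second tool bounds the affinity. It is related to Theorem 2.1 of Robins et al. (2009) and is proved in Section 7.1.

**Lemma 2.** *Let $P_0$ be a probability measure, and let $E_1,\dots,E_k$ be disjoint sets of measure at most $\upsilon$. Let $\Psi_e,\Psi_e'$ be supported in $E_e$, with mean zero, equal $L^2(P_0)$ norms, and absolute values at most $\tau\le1/2$. Assume $n\upsilon\tau^2\le1$. Let $\bar{\mathbb P}$ be the average over $\lambda\in\{\pm1\}^k$ of the $n$-fold product of $(1+\sum_e\lambda_e\Psi_e)\,dP_0$, and define $\bar{\mathbb P}'$ likewise. Then, for an absolute constant $C$,*
$$\bigl(1-\|\bar{\mathbb P}\wedge\bar{\mathbb P}'\|\bigr)^2\le Cn^2\sum_e\|\Psi_e-\Psi_e'\|^2\,\|\Psi_e+\Psi_e'\|^2 .$$

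When one row is flipped, the first factor measures that row. The second factor measures everything else that reveals $\lambda_e$, including the other rows.

## 3. Lower bound for estimating the dose–response curve

**Theorem 2.** *Under (1), the minimax risk in Theorem 1 is at least $cn^{-2/N}$. This remains true if $Y$ is binary and $X$ is known to be uniform.*

*Proof.* Fix smooth functions $\varphi$ and $\psi$, compactly supported in $(0,1)^d$ and $(0,1)$ respectively, with integral zero and absolute value at most 1. We require $\varphi\not\equiv0$ and $\psi=1$ on $[1/4,1/2]$. For a cube $Q$ or an interval $I$, let $\varphi_Q$ and $\psi_I$ be the copies obtained by translating and dilating the argument.

The bound $cn^{-2/N_0}$ is classical. Take $f=1$ and $\mu=\frac12+c_0h^\alpha\sum_I\gamma_I\psi_I(a)$, where the intervals $I$ have length $h\asymp n^{-1/(2\alpha+1)}$. Neighboring hypotheses have Kullback–Leibler divergence at most $Cc_0^2$, and Lemma 1 applies without mixing.

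We may therefore assume $N>N_0$. Put
$$N_*=1+\frac{d+s/\alpha+t/\beta}{2(s+t)} .$$
By (1), $N_1,N_2\le N_*$, and the inequality $N_*>N_0$ implies
$$d>(s+t)(2+1/\alpha). \tag{2}$$
The rest of the proof has three steps.

*Step 1: Two families of distributions.* Let $b$ be a small dyadic number, and let $c_0$ be a small constant. Put $\delta=c_0b^s$ and $\epsilon=c_0b^t$, so that $\epsilon\le\delta$. Let $h$ and $H$ be the largest dyadic numbers not exceeding $b^{s/\alpha}$ and $b^{t/\beta}$.

Partition the treatment axis into *blocks* $I$ of length $\bar h$. Divide the second quarter of each block, on which $\psi_I=1$, into *rows* $I_i$ of length $\underline h$. There are $r=1/(4\underline h)$ rows in all. Define
$$g=\sum_I\psi_I,\qquad g_\gamma=\sum_{i=1}^r\gamma_i\psi_{I_i} .$$
We use one of two families.

| Family | Used when | $\underline h$ | $\bar h$ | $v$ | $w$ |
|---|---|---|---|---|---|
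| I | $N=N_1$ | $H$ | $4\max(h,H)$ | $g_\gamma$ | $g$ |
| II | $N=N_2>N_1$ | $h$ | $4H$ | $g$ | $g_\gamma$ |

In Family II we have $s/\alpha>t/\beta$, so $h\le H$. In both families $vw=g_\gamma$, and $v^2,w^2$ do not depend on $\gamma$.

Partition $[0,1]^d$ into cubes $Q$ of side $b$. For signs $\lambda=(\lambda_{I,Q})$, put
$$\Lambda(a,x)=\sum_{I,Q}\lambda_{I,Q}1_I(a)\varphi_Q(x),$$
and let $Y$ be binary with
$$f=1+\epsilon\Lambda v,\qquad \mu=\tfrac12+\delta\Lambda w\,(1-\epsilon\Lambda v). \tag{3}$$
Since $v$ integrates to zero on each block, $f$ is a density and $p=1$.

We check the smoothness conditions. All bumps in $x$ have width $b$. The bumps of $v$ have width at least $H$, and those of $w$ have width at least $h$. The remaining term $\delta\epsilon\Lambda^2g_\gamma$ has width $\underline h\ge\min(h,H)$ in $a$, and $\delta\epsilon\underline h^{-\alpha}\le Cc_0$ because $\alpha\le\beta$. Thus (3) belongs to $\mathcal P$ for small $c_0$.

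*Step 2: The loss per comparison.* Integrating (3) over $x$ gives
$$\theta_{\gamma,\lambda}=\tfrac12-\delta\epsilon\|\varphi\|_2^2\,g_\gamma .$$
Lemma 1 therefore applies with $\Delta\asymp(\delta\epsilon)^2\underline h$, and $\Delta r\asymp c_0^4b^{2(s+t)}$.

*Step 3: The affinity.* Let $P_0$ be the product of Lebesgue measure and the uniform law on $\{0,1\}$. The density of (3) with respect to $P_0$ is $1+\sum\lambda_{I,Q}\Psi_{I,Q}$, where
$$\Psi_{I,Q}=1_I(a)\varphi_Q(x)\bigl\{\epsilon v+2(2y-1)\,\delta w\,(1-\epsilon^2\varphi_Q^2v^2)\bigr\}. \tag{4}$$
These functions have mean zero and are bounded by $3\delta$. Their norms do not depend on $\gamma$.

Put $\zeta=b^t$ in Family I and $\zeta=b^s$ in Family II. Flipping one $\gamma_i$ changes only the $b^{-d}$ functions (4) belonging to one block. For each of these,
$$\|\Psi-\Psi'\|^2\le Cc_0^2\zeta^2\underline h\,b^d,\qquad \|\Psi+\Psi'\|^2\le Cc_0^2b^{2s}\bar h\,b^d .$$
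Choose $b$ so that
$$n^2b^{d+2s}\zeta^2\,\underline h\,\bar h\asymp1. \tag{5}$$
In either family this says that $b^{s+t}\asymp n^{-1/N}$. By (5) and (2),
$$(n\bar hb^{d+2s})^2\asymp b^{d+2s}\zeta^{-2}\,\bar h/\underline h\le Cb^{\,d-(s+t)(2+1/\alpha)}\to0 .$$
Hence Lemma 2 applies for large $n$, and its right-hand side is at most $Cc_0^4$. For small $c_0$ the affinity is at least $1/2$. Lemma 1 now gives the lower bound $cb^{2(s+t)}\asymp n^{-2/N}$. ∎

## 4. Minimax upper bound

The estimator expands $1/f$ around a preliminary estimate and truncates each multilinear term along a hyperbolic set of resolutions. These ideas come from Kerkyacharian and Picard (1996) and Robins et al. (2017). We then reduce the variance by projecting onto a subspace learned from the data. Learning a subspace from products of sparse observations is familiar from unbalanced matrix and tensor completion; see Montanari and Sun (2018).

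Put $\rho=n^{-1/N}$ and $L=\log_2(1/\rho)$. Fix a small constant $c_1\le1/4$, and set $J=\lfloor c_1L\rfloor$ and $K=\lceil1/c_1\rceil$. Then fix a sufficiently small $\kappa\le c_1/4$. We may assume that $n$ is large, so that $J\ge2\kappa L$. Split the sample into $K+5$ parts of equal size, each of which is used for one purpose only.

**Preliminary estimates.** From the first part, form a histogram estimate of $f$ and a regressogram estimate of $\mu$ on cubes of side about $n^{-1/(2d+2)}$. By Bernstein's inequality, their uniform errors are at most $n^{-c}$ with probability at least $1-1/n$.

Replace these estimates by functions $\bar f\in\mathcal H(\beta,t;B)\cap\{\bar f\ge1/B\}$ and $\bar\mu\in\mathcal H(\alpha,s;B)$ that are nearest in sup norm, up to an error $1/n$. Choosing them from fixed countable dense subsets makes them measurable. If $c_1$ is small, then with the same probability
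$$\|\bar f-f\|_\infty+\|\bar\mu-\mu\|_\infty\le2^{-J}. \tag{6}$$
Let $\bar p(x)=\int\bar f(a,x)\,da$, and define
$$g^{(0)}=(\mu-\bar\mu)\frac{f\bar p}{\bar f},\qquad g^{(1)}=\frac p{\bar p}-\frac f{\bar f},\qquad g^{(i)}=1-\frac f{\bar f}\quad(2\le i\le K).$$
Hölder classes are closed under products and under reciprocals of functions bounded below. By (1), it follows that $g^{(0)}\in\mathcal H(\alpha,s;C)$ and $g^{(i)}\in\mathcal H(\beta,t;C)$ for $i\ge1$. Under (6), all these functions are bounded by $C2^{-J}$.

Since $(\mu-\bar\mu)p=g^{(0)}\{1+g^{(1)}/(1-g^{(2)})\}$, a geometric expansion gives, uniformly in $a$,
$$\theta(a)=\int\bar\mu(a,x)p(x)\,dx+\sum_{q=0}^K\int\prod_{i=0}^qg^{(i)}(a,x)\,dx+O(\rho). \tag{7}$$

For $\phi\in L^2([0,1]^{1+d})$, the inner product $\langle g^{(i)},\phi\rangle$ is the expectation of
$$
\begin{aligned}
&\phi(A,X)\{Y-\bar\mu(A,X)\}\,\bar p(X)/\bar f(A,X) &&\text{for } i=0,\\
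&\textstyle\int\phi(a,X)\,da/\bar p(X)-\phi(A,X)/\bar f(A,X) &&\text{for } i=1,\\
&\textstyle\int\phi-\phi(A,X)/\bar f(A,X) &&\text{for } i\ge2 .
\end{aligned}
\tag{8}
$$
We estimate it by the corresponding sample mean, using a separate part of the sample for each $i$. The variance is at most $C\|\phi\|_2^2/n$.

**Multiresolution terms.** At level $j$, partition $[0,1]^{1+d}$ into dyadic cells with side $h^{(i)}_j$ in $a$ and side $b_j^{(i)}$ in each coordinate of $x$, where
$$h_j^{(0)}=2^{-\lceil j/\alpha\rceil},\quad b_j^{(0)}=2^{-\lceil j/s\rceil},\qquad h_j^{(i)}=2^{-\lceil j/\beta\rceil},\quad b_j^{(i)}=2^{-\lceil j/t\rceil}\quad(i\ge1).$$
Let $D=\lceil\max(\beta,t)\rceil$. Let $P_j^{(i)}$ be the orthogonal projection onto functions that are polynomials of degree at most $D$ in each variable on each cell. Put $Q_J^{(i)}=P_J^{(i)}$ and $Q_j^{(i)}=P_j^{(i)}-P_{j-1}^{(i)}$ for $j>J$.

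The projections $P_j^{(i)}$ are uniformly bounded in sup norm, and they factor into a projection in $a$ and one in $x$. Taylor's theorem in the two directions, together with (6), shows that $g_j^{(i)}=Q_j^{(i)}g^{(i)}$ satisfies
$$g^{(i)}=\sum_{j\ge J}g_j^{(i)},\qquad\|g_j^{(i)}\|_\infty\le C2^{-j}. \tag{9}$$
Let $\hat g_j^{(i)}$ be its unbiased estimate, obtained by applying (8) to an orthonormal basis of the range of $Q_j^{(i)}$. For $\mathbf j=(j_0,\dots,j_q)$ with all $j_i\ge J$, define
$$T_{\mathbf j}(a)=\int\prod_{i=0}^qg^{(i)}_{j_i}(a,x)\,dx,\qquad \hat T_{\mathbf j}(a)=\int\prod_{i=0}^q\hat g^{(i)}_{j_i}(a,x)\,dx .$$
Put $\xi_*=s/(s+t)$ and $\eta_*=t/(s+t)$. The set $\mathcal J$ of retained indices is given by
$$\sum_ij_i\le\begin{cases}L,&q=0,\\ L+\kappa|j_0-\xi_*L|,&q=1,\\ (1+\kappa)L,&2\le q\le K.\end{cases}$$
Every retained index satisfies $\sum j_i\le(1+2\kappa)L$, and every $j_i$ is at most $L$. To a retained $\mathbf j$ with $q\ge1$ we attach the pair $(j,l)=(j_0,\max_{i\ge1}j_i)$, which itself belongs to $\mathcal J$.

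**Spectral projection.** For a pair $(j,l)\in\mathcal J$, write $(\xi,\eta)=(j,l)/L$ and
$$F=\frac\xi\alpha+\frac\eta\beta+d\min\Bigl(\frac\xi s,\frac\eta t\Bigr)-2N,\qquad G=\frac{2\eta}\beta+d\min\Bigl(\frac\xi s,\frac\eta t\Bigr)-2N .$$
Call the pair *spectral* if
$$\eta>\frac12,\qquad\frac\xi\alpha\ge\frac\eta\beta,\qquad F>-2-\frac1{4\alpha}.$$
For such a pair, put $h=h_j^{(0)}$, $H=h_l^{(1)}$ and $b=\max(b_j^{(0)},b_l^{(1)})$. Then $h\le H$. Also put $m=\lfloor2^{-j-l-LG/2}\rfloor$.

Let $\mathcal X$ be the space of functions of $x$ that are polynomials of degree at most $KD$ in each variable on each dyadic cube of side $b$. For each dyadic interval $I$ of length $H$, let $\mathcal A_I\subset L^2(I)$ be the space of piecewise polynomials of degree at most $D$ on dyadic intervals of length $h$. Define
$$M:\mathcal X\to\mathcal A_I,\qquad(Mu)(a)=\int g_j^{(0)}(a,x)u(x)\,dx .$$
Two further parts of the sample give independent estimates of $g_j^{(0)}$, and hence estimates $\hat M_1,\hat M_2$ of $M$. Let $\hat{\mathcal U}_I$ be spanned by eigenvectors for the $m$ largest eigenvalues of
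$$\hat\Gamma=\tfrac12(\hat M_1\hat M_2^*+\hat M_2\hat M_1^*).$$
If $m\ge\dim\mathcal A_I$, take $\hat{\mathcal U}_I=\mathcal A_I$.

Let $\hat\Pi_{j,l}$ be the orthogonal projection in $L^2[0,1]$ onto the span of all products $\chi u$, where $u\in\hat{\mathcal U}_I$ for some $I$ and $\chi$ is a polynomial of degree at most $KD$. Its rank is at most $Cm/H$. Put $\hat\Pi_{\mathbf j}=\hat\Pi_{j,l}$ if $\mathbf j$ is attached to a spectral pair $(j,l)$. In all other cases let $\hat\Pi_{\mathbf j}$ be the identity.

Finally, let $\hat\theta_0(a)$ be the average of $\bar\mu(a,X_i)$ over the last part of the sample. The estimator $\hat\theta$ is
$$\hat\theta_0+\sum_{\mathbf j\in\mathcal J}\hat\Pi_{\mathbf j}\hat T_{\mathbf j},$$
truncated to $[0,1]$.

**Theorem 3.** *Under (1), $\sup_{P\in\mathcal P}\mathbb E\|\hat\theta-\theta\|_2^2\le Cn^{-2/N}$.*

The proof is given in Section 7.5.

## 5. Comparison with estimation at a point

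Removing all rows but one from Family II yields a harder problem at a single dose.

**Proposition 1.** *Assume $1<t/s<\beta/\alpha$ and $N_*>N_0$. Then $N<N_*$. For each $a_0\in(0,1)$ and all large $n$,*
$$\inf_{\hat\theta}\sup_{P\in\mathcal P}\mathbb E\{\hat\theta(a_0)-\theta(a_0)\}^2\ge cn^{-2/N_*}.$$

*Proof.* We have $N_1<N_*$ because $t/\beta<s/\alpha$, and $N_2<N_*$ because $s<t$.

In Family II, keep one block $I$ and one row $I_1$. Translate them so that $\psi_{I_1}(a_0)=1$, and take $v=\psi_I$ and $w=\gamma_1\psi_{I_1}$. The two values of $\gamma_1$ give values of $\theta(a_0)$ that differ by $2\delta\epsilon\|\varphi\|_2^2$. Formula (4) now gives
$$\|\Psi-\Psi'\|^2\le C\delta^2hb^d,\qquad\|\Psi+\Psi'\|^2\le C\epsilon^2Hb^d .$$
Choose $b$ by (5) with $\zeta=b^t$, so that $b^{s+t}\asymp n^{-1/N_*}$. Condition (2) holds, and the calculation in Step 3 shows that the two mixtures have affinity at least $1/2$. Le Cam's two-point bound for these mixtures finishes the proof. ∎

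For example, take $\alpha=s=1$, $t=2$, $\beta=4$ and $d=11$. The integrated risk is of order $n^{-2/3}$, as in univariate regression. The minimax risk at each interior point is at least of order $n^{-24/37}$. The rate $n^{-2/N'}$ of Section 1 is $n^{-12/23}$.

The gap has a simple source. A row is hard to estimate when its covariate pattern is aligned with that of $f$. Since $f$ varies slowly with the dose, making many adjacent rows hard gives them a common pattern. Their outcomes then reveal the pattern, and the spectral projection uses this information.

## 6. Discussions

Theorem 1 covers all indices satisfying (1), including the boundaries between the three regimes, with no logarithmic loss. The covariate density is unknown in the upper bound and known in the lower bound, so knowing it does not improve the rate in this model.

We have not determined the rate when $f$ is rougher than $\mu$ in either direction. In that case $g^{(0)}$ need not have the smoothness of $\mu$, and (9) can fail. Rough designs are known to affect related problems; see Aronow and Lopatto (2026) and Hou and Li (2026). Our estimator also uses the smoothness indices, and we do not address adaptation.

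## 7. Proofs

### 7.1. Proof of Lemma 2

Replace the sample size by a Poisson variable with mean $2n$. The total variation distance between the mixtures is nondecreasing in the sample size, and this Poisson variable is at least $n$ with probability at least $1/2$. The original distance is therefore at most twice the Poissonized distance.

In the Poisson experiment, the sets $E_e$ are independent under both mixtures. Total variation is bounded by Hellinger distance, and squared Hellinger distance is subadditive over products. It suffices to bound the squared Hellinger distance on one set $E$.

Let $W_1,\dots,W_\nu$ be the points in $E$. Relative to the Poisson process with intensity $2nP_0$, the first mixture has likelihood ratio
$$\mathcal L=\tfrac12\prod_i\{1+\Psi(W_i)\}+\tfrac12\prod_i\{1-\Psi(W_i)\}.$$
Put $z=(1-\tau^2)^{-1/2}\le1+\tau^2$. The arithmetic–geometric mean inequality gives $\mathcal L\ge z^{-\nu}$. Hence the squared Hellinger distance is at most $\mathbb E_0z^\nu(\mathcal L-\mathcal L')^2$.

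The generating functional of the Poisson process gives
$$\mathbb E_0z^\nu\mathcal L\mathcal L'=e^{2nP_0(E)(z-1)}\cosh\bigl(2nz\langle\Psi,\Psi'\rangle\bigr),$$
and similarly for $\mathcal L^2$ and $\mathcal L'^2$. Since $\|\Psi\|=\|\Psi'\|$, it follows that
$$\mathbb E_0z^\nu(\mathcal L-\mathcal L')^2=4e^{2nP_0(E)(z-1)}\sinh\Bigl(\frac{nz}2\|\Psi+\Psi'\|^2\Bigr)\sinh\Bigl(\frac{nz}2\|\Psi-\Psi'\|^2\Bigr).$$
The exponent and both arguments are bounded, because $n\upsilon\tau^2\le1$. The lemma follows. ∎

### 7.2. Variances of the multilinear terms

From now on we condition on the first part of the sample and assume (6). For $\mathbf j\in\mathcal J$ and a nonempty set $S\subset\{0,\dots,q\}$, put
$$e_S(a)=\int\prod_{i\in S}\bigl(\hat g^{(i)}_{j_i}-g^{(i)}_{j_i}\bigr)\prod_{i\notin S}g^{(i)}_{j_i}\,dx .$$
Then $\hat T_{\mathbf j}-T_{\mathbf j}=\sum_Se_S$. Abbreviate $h_i=h^{(i)}_{j_i}$ and $b_i=b^{(i)}_{j_i}$, and define
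$$V_S=\prod_{i\notin S}4^{-j_i}\cdot\frac{\min_{i\in S}b_i^d}{\prod_{i\in S}(nh_ib_i^d)} .$$

**Lemma 3.** *We have $\mathbb E\|e_S\|_2^2\le CV_S$. If $0\in S$, then also $\mathbb E\langle\phi,e_S\rangle^2\le Ch_0V_S\|\phi\|_2^2$ for every $\phi\in L^2[0,1]$.*

*Proof.* The errors $\hat g^{(i)}_{j_i}-g^{(i)}_{j_i}$ are independent and centered. By (8), their covariance operators are dominated by $(C/n)Q^{(i)}_{j_i}$. Tensor products preserve this ordering. Thus, for any finite signed measure $\omega$ on $[0,1]^{1+d}$,
$$\mathbb E\Bigl(\int\prod_{i\in S}\bigl(\hat g^{(i)}_{j_i}-g^{(i)}_{j_i}\bigr)\,d\omega\Bigr)^2\le\Bigl(\frac Cn\Bigr)^{|S|}\iint\prod_{i\in S}Q^{(i)}_{j_i}(z,z')\,d\omega(z)\,d\omega(z').$$
The kernel $Q^{(i)}_{j_i}$ is bounded by $C/(h_ib_i^d)$. It vanishes unless $|a-a'|\le Ch_i$ and $\|x-x'\|_\infty\le Cb_i$.

For the first claim, take $d\omega=\prod_{i\notin S}g^{(i)}_{j_i}(a,x)\,dx$ on the section with $a$ fixed, and use (9). For the second, take $d\omega=\phi(a)\prod_{i\notin S}g^{(i)}_{j_i}\,da\,dx$ and also use
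$$\iint_{|a-a'|\le Ch_0}|\phi(a)\phi(a')|\,da\,da'\le Ch_0\|\phi\|_2^2. \qquad∎$$

### 7.3. Two inequalities for the exponents

**Lemma 4.** *Let $\sigma=|\xi-\xi_*|+|\eta-\eta_*|$. There is a constant $c_2\in(0,1)$ such that, for all sufficiently small $\kappa$ and all $\xi,\eta\ge0$ with $\xi+\eta\le1+\kappa|\xi-\xi_*|$,*
$$F+\min\{4(1-\eta),2\}\le-c_2\sigma, \tag{10}$$
$$\min(F,G)+4-2(\xi+\eta)\le-c_2\sigma. \tag{11}$$

*Proof.* It suffices to treat the triangle $\xi+\eta\le1$. Indeed, every other admissible point lies within $\ell_1$ distance $\kappa\sigma$ of the triangle, and the left-hand sides are Lipschitz.

For (10), consider first $\Phi(\xi)=F(\xi,1-\xi)+\min(4\xi,2)$. This function is affine between consecutive points among $0,\xi_*,1/2,1$. The inequality $N\ge N_0$ gives $\Phi(0)\le-4$ and $\Phi(1)\le-2$. The inequality $N\ge N_2$ gives $\Phi(\xi_*)\le0$, and it can be written as
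$$d+t/\beta\le2(s+t)N-s(4+1/\alpha). \tag{12}$$
Consequently,
$$\Phi(\tfrac12)=\tfrac12\Bigl(\frac1\alpha+\frac1\beta+\frac dt+4-4N\Bigr)\le\frac{t-s}{2t}\Bigl(4+\frac1\alpha-2N\Bigr)\le-\frac{1/2-\xi_*}{\alpha}.$$
Thus $\Phi(\xi)\le-c|\xi-\xi_*|$ on $[0,1]$. Inside the triangle,
$$F(\xi,\eta)\le F(1-\eta,\eta)-(1-\xi-\eta)/\alpha .$$
The left-hand side of (10) is therefore at most $-c|\eta-\eta_*|-(1-\xi-\eta)/\alpha\le-c'\sigma$.

For (11), let $F_*$ be whichever of $F,G$ is smaller at $(\xi_*,\eta_*)$. The segment from the origin to that point divides the triangle into two pieces, and $F_*+4-2(\xi+\eta)$ is affine on each. Its value at $(\xi_*,\eta_*)$ is $2(N_1-N)\le0$. Its value at the origin is at most $-2/\alpha$, and its values at $(1,0)$ and $(0,1)$ are at most $-2$. This proves (11). ∎

### 7.4. The error of the spectral projection

We use Theorem 3.1 of Bandeira and van Handel (2016). If an $R\times R$ matrix $W$ has independent centered Gaussian entries with variances $v_{uu'}$, then
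$$\mathbb E\|W\|\le C\Bigl\{\max_u\Bigl(\sum_{u'}v_{uu'}\Bigr)^{1/2}+\max_{u'}\Bigl(\sum_uv_{uu'}\Bigr)^{1/2}+\bigl(\log(2R)\max_{u,u'} v_{uu'}\bigr)^{1/2}\Bigr\}. \tag{13}$$
Here and below, $\|\cdot\|$ applied to a matrix or operator is the operator norm.

**Lemma 5.** *Fix $c_*>0$. Let $(Z_i)_{i\le n}$ and $(Z_i')_{i\le n}$ be two independent i.i.d. sequences of $R\times k$ matrices, with $R,k\le n^{1/c_*}$. Suppose that each matrix has at most one nonzero entry, of absolute value at most 1, and that any given entry is nonzero with probability at most $\omega/n$. If $\omega R\le n^{-c_*}$ and $\Omega:=\omega^2Rk\ge n^{c_*}$, then*
$$\mathbb E\Bigl\|\sum_{i,i'}(Z_i-\mathbb EZ_i)(Z'_{i'}-\mathbb EZ'_{i'})^\top\Bigr\|\le C(c_*)\sqrt\Omega .$$

*Proof.* By symmetrizing each sequence, it suffices to bound $\mathbb E\|\sum\varepsilon_i\varepsilon'_{i'}Z_iZ_{i'}'^\top\|$ for independent random signs. Call $(i,i')$ a *collision of type $(u,u')$* if the nonzero entries of $Z_i$ and $Z'_{i'}$ lie in the same column and in rows $u$ and $u'$. Only collisions contribute to the sum, and each contributes to the single entry $(u,u')$.

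With probability at least $1-n^{-3}$, the following three statements hold for large $n$.

1. Each column is used by at most $K_0=K_0(c_*)$ members of each sequence. This follows from the binomial tail bound and $\omega R\le n^{-c_*}$.
2. Each row is used by at most $2\omega k$ members of each sequence. This follows from Chernoff's bound and $\omega k=\Omega/(\omega R)\ge n^{c_*}$.
3. Each type has at most $C(\Omega/R+\log n)$ collisions. The number of collisions with a given $u$, or with a given $u'$, is at most $C\Omega$.

To verify the third statement, condition on one sequence satisfying the first two. The relevant counts are then sums of independent variables in $[0,K_0]$, with means at most $2\Omega/R$ and $2\Omega$ respectively. Bernstein's inequality and a union bound give the claim.

The exceptional event contributes at most $n^2\cdot n^{-3}$. On its complement, number the members of each sequence within each column. For fixed $e,e'\le K_0$, consider the collisions between the $e$th member of the first sequence and the $e'$th member of the second. These collisions use each index at most once, so their signs $\varepsilon_i\varepsilon'_{i'}$ are independent.

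Replacing these signs by standard Gaussian variables gives an upper bound, up to a factor $\sqrt{\pi/2}$. The resulting matrix has independent entries, with variances bounded by the numbers of collisions of each type. By (13), its expected norm is at most
$$C\Bigl\{\sqrt\Omega+\sqrt{(\Omega/R+\log n)\log(2R)}\Bigr\}\le C\sqrt\Omega .$$
Summing over the $K_0^2$ choices of $(e,e')$ completes the proof. ∎

**Lemma 6.** *If $\mathbf j\in\mathcal J$ is attached to a spectral pair $(j,l)$, then*
$$\mathbb E\|T_{\mathbf j}-\hat\Pi_{\mathbf j}T_{\mathbf j}\|_2^2\le C\,4^{-(j_1+\dots+j_q)}\Bigl\{\frac{4^{-j}}{m+1}+2^{LF/2}+2^{-j}\rho\Bigr\}.$$

*Proof.* Fix an interval $I$ of length $H$. Put $R=H/h$, $k=b^{-d}$ and $\Gamma=MM^*$. By (9), $\operatorname{tr}\Gamma\le CH4^{-j}$. Note also that $2^{LF}\asymp k/(n^2hH)$.

*The error in $\hat\Gamma$.* Let $W_e=\hat M_e-M$ for $e=1,2$. The variance bound after (8) gives
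$$\mathbb E\|W_eM^*\|_{\mathrm{HS}}^2\le\frac{CR}{n}\operatorname{tr}\Gamma\le\frac{CRH4^{-j}}n. \tag{14}$$

To bound $W_1W_2^*$, choose orthonormal bases of $\mathcal A_I$ and $\mathcal X$ whose elements are each supported on one interval or one cube. Then $\hat M_e$ is a sample mean of matrices with entries
$$\{Y-\bar\mu(A,X)\}\frac{\bar p(X)}{\bar f(A,X)}\,\bigl[Q_j^{(0)}(\phi\otimes u)\bigr](A,X),$$
where $\phi$ and $u$ range over the two bases. Each such matrix has at most $C$ nonzero entries, all bounded by $C(hb^d)^{-1/2}$. A given entry is nonzero with probability at most $Chb^d$. Split each matrix into a bounded number of matrices with at most one nonzero entry. We apply Lemma 5 to these, after rescaling, with $\omega\asymp nhb^d$.

We check its two conditions. For a spectral pair, $\xi\le1/2+2\kappa\le5/8$. Therefore
$$\omega R\asymp\frac{nH}k\asymp2^{L(\xi/\alpha-N-F)}\le2^{-L/(8\alpha)} .$$
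Also $\Omega\asymp2^{-LF}$. Since $\eta\le1$, inequality (10) gives
$$-F\ge\min\{4(1-\eta),2\}+c_2|\eta-\eta_*|\ge c_2\xi_* .$$
Both conditions hold, and Lemma 5 yields
$$\mathbb E\|W_1W_2^*\|\le\frac{C\omega\sqrt{Rk}}{n^2hb^d}\le\frac{C\sqrt{Rk}}n .$$
Because $j\le L$, we have $(nh)^{-1}\le C\rho^2$. Combining the last display with (14) gives
$$\mathbb E\|\hat\Gamma-\Gamma\|\le CH\bigl(2^{LF/2}+2^{-j}\rho\bigr). \tag{15}$$

*The error of projection.* Let $\Pi^\perp$ be the projection onto the orthogonal complement of $\hat{\mathcal U}_I$ in $\mathcal A_I$. By Weyl's inequality,
$$\|\Pi^\perp M\|^2=\|\Pi^\perp\Gamma\Pi^\perp\|\le\frac{\operatorname{tr}\Gamma}{m+1}+2\|\hat\Gamma-\Gamma\|. \tag{16}$$

On $I\times[0,1]^d$, write
$$\prod_{i=1}^qg^{(i)}_{j_i}(a,x)=\sum_{e=0}^{KD}\chi_e(a)u_e(x),$$
where the $\chi_e$ are Legendre polynomials on $I$ with $|\chi_e|\le1$. By (9), $\|u_e\|_\infty\le C2^{-(j_1+\dots+j_q)}$.

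If $b=b_l^{(1)}$, then $u_e\in\mathcal X$. Otherwise $g_j^{(0)}(a,\cdot)\in\mathcal X$. In either case $T_{\mathbf j}=\sum_e\chi_eM\tilde u_e$ on $I$, where $\tilde u_e$ is the projection of $u_e$ onto $\mathcal X$. The range of $\hat\Pi_{\mathbf j}$ contains every $\chi_e\hat{\mathcal U}_I$, so
$$\|T_{\mathbf j}-\hat\Pi_{\mathbf j}T_{\mathbf j}\|_{L^2(I)}\le C2^{-(j_1+\dots+j_q)}\|\Pi^\perp M\| .$$
Square this inequality, apply (15) and (16), and sum over the $1/H$ intervals. ∎

### 7.5. Proof of Theorem 3

The failure of (6) contributes at most $1/n\le\rho^2$ to the risk. Under (6), the mean squared error of $\hat\theta_0$ for the first term of (7) is at most $C/n$. We bound the remaining errors in root mean square and add them by Minkowski's inequality.

*Omitted terms.* By (9), $\|T_{\mathbf j}\|_\infty\le C2^{-\sum j_i}$. The omitted terms with $q=0$, $q=1$ and $q\ge2$ contribute at most
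$$C2^{-L},\qquad C\sum_{j_0}2^{-L-\kappa|j_0-\xi_*L|},\qquad CL^K2^{-(1+\kappa)L},$$
respectively. Each of these is $O(\rho)$.

*Retained terms with $q=0$.* By Lemma 3, these contribute at most
$$C\sum_{j\le L}(2^{j/\alpha}/n)^{1/2}\le C\rho,$$
since $N\ge N_0$.

For $q\ge1$, we use the decomposition
$$\hat\Pi_{\mathbf j}\hat T_{\mathbf j}-T_{\mathbf j}=(\hat\Pi_{\mathbf j}T_{\mathbf j}-T_{\mathbf j})+\sum_S\hat\Pi_{\mathbf j}e_S .$$
There are $O(L^{K+1})$ retained indices. Terms with mean square at most $C\rho^22^{-cL}$ therefore contribute $O(\rho)$ in total. We call such terms *negligible*.

*Sets $S$ other than $\{0,i\}$.* We show that all of these are negligible, using $\|\hat\Pi_{\mathbf j}e_S\|_2\le\|e_S\|_2$.

If $|S|=1$, at least one factor lies outside $S$. Hence $V_S\le C4^{-J}2^{L/\alpha}/n\le C4^{-J}\rho^2$.

If $S=\{i,i'\}$ with $i,i'\ge1$ and $j_i\ge j_{i'}$, then $j_i+j_{i'}\le L$ and $j_{i'}\le L/2$. By (1) and (10),
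$$V_S\le C4^{-J}2^{LF(j_i/L,\ j_{i'}/L)}\le C4^{-J}\rho^2 .$$

Suppose now that $|S|=\nu+1\ge3$. Put $w_0=j_0/s$ and $w_i=j_i/t$ for $i\ge1$, and let $W=\sum_Sw_i-\max_Sw_i$. Since $t\ge s$ and $\max_Sw_i\ge W/\nu$,
$$(1+\kappa)L\ge\sum_Sj_i\ge tW+s\max_Sw_i\ge(t+s/\nu)W .$$
It follows that
$$V_S\le Cn^{-(\nu+1)}\,2^{(1+\kappa)L\{1/\alpha+\nu d/(s+\nu t)\}} .$$
Use (12) to bound $d$. The resulting coefficient of $1/\alpha$ is $1-\nu s/(s+\nu t)\ge0$, so we may then use $1/\alpha\le N-2$. This gives
$$\frac1\alpha+\frac{\nu d}{s+\nu t}\le N-2+\frac{\nu\{(s+2t)N-2s\}}{s+\nu t}\le(\nu+1)N-2-\frac{4s}{s+2t}.$$
Since $\nu\le K$, these terms are negligible when $\kappa$ is small.

*The leading terms.* It remains to bound
$$\mathcal R_{\mathbf j}=\mathbb E\|T_{\mathbf j}-\hat\Pi_{\mathbf j}T_{\mathbf j}\|_2^2+\sum_{i=1}^q\mathbb E\|\hat\Pi_{\mathbf j}e_{\{0,i\}}\|_2^2 .$$
Let $(j,l)$ be the pair attached to $\mathbf j$. Put $\iota=1$ if $q=1$ and $\iota=4^{-J}$ if $q\ge2$. Then
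$$V_{\{0,i\}}\le C\iota\,2^{LF},\qquad4^{-(j_1+\dots+j_q)}\le\iota\,4^{-l}.$$

If the pair is not spectral, then $\mathcal R_{\mathbf j}\le C\iota2^{LF}$. Moreover $F\le-2-c\sigma$ in each of the three possible cases:

- If $\eta\le1/2$, this is (10).
- If $\xi/\alpha<\eta/\beta$, then $F<G$, and it follows from (11) and $\xi+\eta\le1+\kappa\sigma$, for small $\kappa$.
- If $F\le-2-1/(4\alpha)$, it follows from $\sigma\le3$.

If the pair is spectral, then $\hat\Pi_{\mathbf j}$ is independent of $e_{\{0,i\}}$ and has rank at most $Cm/H$. The second part of Lemma 3 gives
$$\mathbb E\|\hat\Pi_{\mathbf j}e_{\{0,i\}}\|_2^2\le C\iota\,m\,\frac hH\,2^{LF}\le C\iota\,m\,2^{LG}.$$
By Lemma 6, the choice of $m$, and $l>L/2$,
$$\mathcal R_{\mathbf j}\le C\iota\bigl\{2^{L(G/2-\xi-\eta)}+2^{L(F/2-2\eta)}+2^{-J}\rho^2\bigr\}.$$
Here $G\le F$ and $\eta>1/2$. By (11) and (10) respectively, the first two terms in braces are at most $\rho^22^{-c_2L\sigma/2}$.

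In every case, therefore,
$$\mathcal R_{\mathbf j}\le C\iota\rho^2\bigl(2^{-cL\sigma}+2^{-J}\bigr).$$
The terms with $q\ge2$ are negligible, and so is the part involving $2^{-J}$. What remains contributes at most
$$C\rho\sum_{j,l}2^{-c(|j-\xi_*L|+|l-\eta_*L|)/2}\le C\rho .$$
Together with (7), this proves Theorem 3. Theorems 2 and 3 give Theorem 1. ∎
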